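\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\vin}{v^{\textup{in}}}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathsf T}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}
\title{Instantaneous concentration of energy for the Euler equations\\ with generic H\"older data, in two and more dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $d\ge2$ and $p>2$. We show that if $\beta\ge0$ is small, then for a generic divergence-free datum in the little H\"older space of exponent $\beta$ on $\T^d$, every admissible weak solution of the Euler equations is unbounded in $L^p$ of every ball as $t\downarrow0$. In particular, such data have no continuous or bounded admissible solution on any time interval. For generic continuous data this holds for all $p>2$ at once, so the energy is the only Lebesgue norm above $L^1$, apart from those it dominates, that the equations control. The mechanism is planar and uses no vortex stretching.
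\end{abstract}

\section{Introduction}
We consider the incompressible Euler equations
\begin{equation}\label{e:euler}
\partial_tv+(v\cdot\nabla)v+\nabla P=0,\qquad \Div v=0,\qquad v|_{t=0}=\vin
\end{equation}
on $\T^d=(\R/\Z)^d$, $d\ge2$. A weak solution is \emph{admissible} if its energy never exceeds that of $\vin$. For data in $C^{1+\varepsilon}$, the classical solution is the only admissible one while it exists \cite{BDS,Li}. For arbitrary rougher data, convex integration gives two existence results.

\begin{thm}\label{t:known} Let $\vin$ be divergence-free.
\begin{enumerate}
\item \cite{KMY} If $\vin\in C^{\bar\beta}(\T^3)$ and $\beta<\bar\beta<1/3$, there are infinitely many weak solutions in $C^\beta_{x,t}$.
\item \cite{DW} If $\vin\in L^2(\T^d)$, there is a global admissible weak solution.
\end{enumerate}
\end{thm}

The first result comes from the schemes that settled Onsager's conjecture \cite{Is,BDSV}, and its solutions gain energy. Those of the second are only known to lie in $L^\infty_tL^2_x$. Solutions that are both H\"older continuous and admissible exist for an $L^2$-dense set of data \cite{DRS}. Khor, Miao and Ye \cite{KMY}, whose weak solutions are continuous by definition, asked whether every non-smooth H\"older datum has an energy dissipative solution.

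Our main result shows that it need not. In fact, the integrability in Theorem \ref{t:known}(2) cannot be improved, even for continuous data in two dimensions. Let $\mathcal X^\beta$ be the closure of the smooth divergence-free fields in $C^\beta(\T^d)$.

\begin{thm}\label{t:main}
Let $d\ge2$ and $p\in(2,\infty]$. There is $\beta_0=\beta_0(d,p)>0$ such that for each $\beta\in[0,\beta_0]$, the following holds for all $\vin$ in a dense $G_\delta$ subset of $\mathcal X^\beta$.
\begin{enumerate}
\item Every admissible weak solution $v$ of \eqref{e:euler}, on any time interval, satisfies
\[\limsup_{t\downarrow0}\|v(t)\|_{L^p(B)}=\infty\qquad\text{for every ball }B.\]
\item Any Leray--Hopf solutions $v^\nu$ of the Navier--Stokes equations with datum $\vin$ satisfy $\sup_{t\le T}\|v^\nu(t)\|_{L^p(B)}\to\infty$ as the viscosity $\nu\to0$, for every $T>0$ and every ball $B$.
\item If $d=2$, there is exactly one global admissible solution, and it conserves energy.
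\end{enumerate}
For $\beta=0$, one set of data works for all $p>2$.
\end{thm}

Thus for small exponents the energy gain in Theorem \ref{t:known}(1) is forced by the equations. Theorem \ref{t:main} follows from a quantitative statement.

\begin{thm}\label{t:quant}
Let $d\ge2$ and $p\in(2,\infty)$. There is $\beta_0>0$ with the following property. Given a divergence-free trigonometric polynomial $v^0$ and a ball $B$, for every large integer $N$ there are a smooth divergence-free $\vin_N$ and numbers $t_N\in(0,1/N]$, $r_N>0$ such that
\[\|\vin_N-v^0\|_{C^{\beta_0}}\le N^{-1/2},\qquad \|v(t_N)\|_{L^p(B)}\ge N^{1/2}.\]
Here $v$ is any admissible weak solution on $[0,t_N]$, or any Leray--Hopf solution with $\nu<r_N$, whose datum is within $r_N$ of $\vin_N$ in $L^2$.
\end{thm}

When $d=2$, this applies to the global smooth solution with datum $\vin_N$.

Most earlier results below Lipschitz regularity concern the loss of derivatives: see \cite{BT} for shear flows and \cite{CMO,Lu,JMO} for supercritical Sobolev spaces. Guo, Xiong and Zhao \cite{GXZ} proved inflation of the $C^\alpha$ norm in the plane, with solutions that stay small in $C^0$. The closest result on the size of the velocity is due to Chen and Xie \cite{CX}. They expand a vortex ring in the flow of Hill's vortex, and so amplify $L^p$ norms on $\R^3$ by an arbitrary factor. That mechanism is vortex stretching, which planar flows do not have. Part 3 of Theorem \ref{t:main} is Galeati's argument \cite{Ga} in a different topology.

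We use the Kelvin--Helmholtz instability instead. Two layers sliding past each other in a thin channel can focus their energy at a point. The difficulty is that the same instability amplifies errors by a factor exponential in the inverse thickness. We avoid this by prescribing particle positions at both ends of the time interval, and reading off the initial velocity afterwards. This two-point problem turns out to have polynomial bounds.

Several ingredients are classical. The two-layer model is studied in \cite{Br97}. It is equivalent to the equations of self-focusing in geometric optics, whose collapse goes back to Talanov \cite{Ta}. The layer coordinates, and the invariant behind Lemma \ref{l:inter}, come from the theory of Benney's equations \cite{Za}. The two-point problem is Arnold's least action principle \cite{Ar}, for which Brenier \cite{Br89} gave a criterion in terms of the Hessian of the pressure. That criterion fails for our flows, and Section \ref{s:coercive} replaces it. Duchon and Robert \cite{DR} treated vortex sheets as a boundary value problem in time, and such problems also appear in OpenAI's 2026 construction of Euler blow-up (see also \cite{Zh}). The standard justifications of the thin-channel limit \cite{Gr,Br03} need convex profiles and do not apply here.

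Our $\beta_0$ is small, and we have not computed it. We do not know whether the case $p=\infty$ extends to all $\beta<1/3$ on the torus. Since the concentration is brief, we also do not exclude solutions in $L^3_{x,t}$.

Section \ref{s:notation} fixes notation. Section \ref{s:outline} states two propositions and deduces the theorems. The first proposition is proved in Sections \ref{s:cell} and \ref{s:coercive}, and the second in Section \ref{s:insert}. The Appendix recalls the relative energy inequality.

\section{Notation}\label{s:notation}
We write $(\nabla f)_{ij}=\partial_jf_i$, and $\PP$ for the Leray projection, which is the identity on constants. Letter subscripts such as $t,x,b$ denote derivatives.

\begin{defn}
An \emph{admissible weak solution} on $[0,T]$ is a weakly continuous map $v:[0,T]\to L^2(\T^d)$ that solves \eqref{e:euler} in distributions, with $v(0)=\vin$ and $\|v(t)\|_{L^2}\le\|\vin\|_{L^2}$ for all $t$.
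\end{defn}

By weak continuity, a bound on $\|v(t)\|_{L^p(B)}$ for almost every $t$ holds for every $t$.

Our functions depend on a large integer $N$. We write $X\lesssim Y$, or $X=O(Y)$, if $|X|\le N^CY$ for large $N$. A smooth function is \emph{moderate} if each of its derivatives, including the function itself, is $O(1)$. It is \emph{negligible} if each derivative decays faster than every power of $1/N$.

\section{Outline of the construction}\label{s:outline}
\subsection{Parameters and their restrictions}
Fix $d\ge2$ and $p\in(2,\infty)$. The parameters are chosen in this order: $J_0=J_0(d)$; a real number $n\in(3,p+1)$; a large $m=m(n,p)$; an order of expansion $J=J(J_0)$; a large integer $A$; and finally $N$. We set
\[T=1-N^{-m},\qquad \delta=N^{-A},\qquad h=\delta^4 .\]
The exponent implicit in $\lesssim$ never depends on $A$. Thus any quantity that is $O(\delta)$ is small once $A$ is large.

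\subsection{The main propositions}
The \emph{cell} is the long thin torus $\mathcal C=(\R/4N\Z)\times(\R/2h\Z)$. For a divergence-free field $U$ on $\mathcal C\times[0,T]$, let $D_U=\partial_t+U\cdot\nabla$, and let $Z(a,t)=a+\Xi(a,t)$ be its flow. The second variation of the action is
\[Q(\xi)=\int_0^T\!\!\int_{\mathcal C}|D_U\xi|^2+\xi\cdot(\xi\cdot\nabla)(D_UU).\]

\begin{prop}[The cell flow]\label{p:cell}
For every $J_0$ there is an integer $A_0\ge2$ such that the following holds for large $N$, with $\Lambda=N^{A_0}\ge1/h$. There are a smooth divergence-free $U$ and a smooth $P$ on $\mathcal C\times[0,T]$ with
\begin{gather}
\|U(0)\|_{C^0}\le C,\qquad \frac1{|\mathcal C|}\int_{\mathcal C}|U(T)|^p\ge N^{2p},\label{e:gain}\\
\|\Xi\|_{C^{10}}\le\Lambda,\qquad \|\nabla Z^\TT Z_{tt}+\nabla(P\circ Z)\|_{C^4}\le\Lambda^{-J_0}.\label{e:approx}
\end{gather}
Moreover, every smooth divergence-free $\xi$ that vanishes at $t=0$ and $t=T$ satisfies
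\begin{equation}\label{e:coercive}
Q(\xi)\ge\Lambda^{-1}\int_0^T\!\!\int_{\mathcal C}|D_U\xi|^2 .
\end{equation}
\end{prop}

\begin{prop}[Insertion]\label{p:insert}
There is $J_0=J_0(d)$ with the following property. Let $\Lambda$ be as in Proposition \ref{p:cell}, and put $\mu=(4N\Lambda^{J_0})^{-1}$ and $\theta=N\mu$. Let $v^0$ and $B$ be as in Theorem \ref{t:quant}. For large $N$ there is a divergence-free $W\in C([0,\theta T];C^1(\T^d))$ with $W_t\in L^2_{x,t}$ such that
\begin{gather}
\|W\|_{L^\infty}+\theta\|\nabla W\|_{L^\infty}\le\mu^{-1/4},\qquad
\|\PP(W_t+W\cdot\nabla W)\|_{L^1_tL^2_x}\le\exp(-\mu^{-1/2}),\label{e:W1}\\
\|W(0)-v^0\|_{C^0}\le C/N,\qquad \|W(\theta T)\|_{L^p(B)}\ge N/C.\label{e:W2}
\end{gather}
\end{prop}

\subsection{Proof of Theorems \ref{t:main} and \ref{t:quant} using the propositions}
By \eqref{e:W1}, $\|W(0)-v^0\|_{C^1}\le\mu^{-2}\le N^{A_1}$ with $A_1=A_1(d,p)$. Put $\beta_0=1/(4+4A_1)$. Interpolation with \eqref{e:W2} gives $\|W(0)-v^0\|_{C^{\beta_0}}\le CN^{-3/4}$. Let $\vin_N$ be a sufficiently fine mollification of $W(0)$, and let $t_N=\theta T$. If $r_N$ is small enough, Lemma \ref{l:relative} gives
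\[\|v(t_N)-W(t_N)\|_{L^2}\le2\exp(\mu^{-1/4}-\mu^{-1/2}).\]
At time $t_N$, pair $v$ with $1_B|W|^{p-2}W/\|W\|_{L^p(B)}^{p-1}$. This field has norm one in the dual of $L^p(B)$ and is bounded by $\mu^{-p}$. Hence $\|v(t_N)\|_{L^p(B)}\ge N/C-1$, which proves Theorem \ref{t:quant}.

It suffices to prove Theorem \ref{t:main} for $p<\infty$. Given a ball $B$ and $k\in\mathbb N$, consider the data for which $\sup_{t\le1/k}\|v(t)\|_{L^p(B)}>k$ holds for all admissible solutions on $[0,1/k]$, and for all Leray--Hopf solutions with small enough viscosity. Trigonometric polynomials are dense in $\mathcal X^\beta$, so by Theorem \ref{t:quant} this set has dense interior. Intersecting these interiors over $k$ and over rational balls gives parts 1 and 2. For $\beta=0$ we also intersect over a sequence $p\downarrow2$.

Let $d=2$, and let $v_\varphi$ be the global solution with smooth datum $\varphi$. Let $\mathcal U_k$ be the union over all $\varphi$ of the open $L^2$ balls with centre $\varphi$ and radius $k^{-1}\exp(-\int_0^k\|\nabla v_\varphi\|_{L^\infty})$. Its trace on $\mathcal X^\beta$ is open and dense. Let $\vin\in\bigcap_k\mathcal U_k$, with corresponding centres $\varphi_k\to\vin$. By Lemma \ref{l:relative}, $v_{\varphi_j}$ is within $1/k$ of $v_{\varphi_k}$ in $C([0,k];L^2)$ for large $j$, and so is every admissible solution from $\vin$. So $v_{\varphi_k}$ converges strongly to an energy conserving solution, which is the only admissible one. \qed

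\subsection{Proof sketch for the propositions}
\begin{enumerate}
\item We find a self-similar two-layer flow whose velocity at the singular time is of size $|x|^{-1/(n-1)}$. As $n\downarrow3$, this approaches the limit allowed by finite energy.
\item We replace the vortex sheet by a continuum of thin layers, and correct the result to high order in $\delta$.
\item We prove \eqref{e:coercive}, by different arguments for long and short waves.
\item We tile $\T^d$ with small copies of the cell flow, add the flow of $v^0$, and solve a two-point problem for the correction. Only frequencies close to those of the cell need correcting. The others are exponentially small, because the flow of $v^0$ is analytic.
\end{enumerate}

\section{The cell flow}\label{s:cell}
\subsection{A collapsing two-layer flow}
For functions $w>0$ and $\sigma\in(-1,1)$ of $(x,t)$, consider
\begin{equation}\label{e:two}
w_t+\tfrac12(\sigma w^2)_x=0,\qquad \sigma_t-\tfrac12\big((1-\sigma^2)w\big)_x=0.
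\end{equation}
The thicknesses and velocities of the two layers are
\[\rho_1=\tfrac12(1-\sigma),\quad\rho_2=\tfrac12(1+\sigma),\qquad u_1=\rho_2w,\quad u_2=-\rho_1w .\]
Put $V=u_1+u_2=\sigma w$ and $E=-u_1u_2=\frac14(1-\sigma^2)w^2$. Then $\rho_1u_1+\rho_2u_2=0$, and \eqref{e:two} gives
\begin{equation}\label{e:EV}
\partial_t\rho_i+\partial_x(\rho_iu_i)=0,\qquad E_t+(VE)_x=0,\qquad V_t+VV_x=E_x.
\end{equation}

\begin{lem}\label{l:selfsimilar}
Let $n>3$ and $\tau=1-t$. There are $\sigma_*<1$ and a smooth solution of \eqref{e:two} on $\{\tau\ge0\}\setminus\{x=\tau=0\}$ with $w>0$ and $|\sigma|\le\sigma_*$ which is invariant under
\begin{equation}\label{e:scaling}
(w,\sigma)(x,\tau)\mapsto(\lambda w,\sigma)(\lambda^{n-1}x,\lambda^n\tau),\qquad\lambda>0 .
\end{equation}
Consequently $w$ is comparable to $(|x|^{1/(n-1)}+\tau^{1/n})^{-1}$, and $|w_x|+w|\sigma_x|\le C/\tau$.
\end{lem}

\begin{proof}
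Let $\Theta$ be the even solution of
\[\big((1-\sigma^2)^2\Theta'\big)'=-n(n-3)(1-\sigma^2)\Theta,\qquad\Theta(0)=1.\]
If $\Theta$ were positive on $[0,1)$, we would have $\Theta'\le-c(1-\sigma^2)^{-2}$ near $1$ with $c>0$, which is absurd. So $\Theta$ has a first positive zero $\sigma_*<1$, and $\Theta'(\sigma_*)<0$. Define $\Psi$ by
\[(n-1)\Psi=\tfrac12(1-\sigma^2)\Theta'-n\sigma\Theta .\]
The equation for $\Theta$ gives $\Psi'=-\sigma\Theta'-\frac n2\Theta$. Hence $x=w^{1-n}\Psi(\sigma)$ and $\tau=w^{-n}\Theta(\sigma)$ satisfy
\begin{equation}\label{e:hodograph}
x_\sigma=\tfrac12w^2\tau_w-\sigma w\tau_\sigma,\qquad x_w=-\tfrac12(1-\sigma^2)\tau_\sigma-\sigma w\tau_w .
\end{equation}
Since $\Theta$ and $\Theta'$ have no common zero,
\[x_w\tau_\sigma-x_\sigma\tau_w=-\tfrac12(1-\sigma^2)\tau_\sigma^2-\tfrac12w^2\tau_w^2<0 .\]
This Jacobian equals $w^{-2n}(n\Psi'\Theta-(n-1)\Psi\Theta')$. So $\Psi\Theta^{-(n-1)/n}$ is strictly decreasing on $(-\sigma_*,\sigma_*)$. Its range is $\R$, because $\Psi$ is odd and $\Psi(\sigma_*)<0$. Therefore $(w,\sigma)\mapsto(x,\tau)$ is a diffeomorphism from $(0,\infty)\times[-\sigma_*,\sigma_*]$ onto the punctured half-plane. The relations \eqref{e:hodograph} say that the forms
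\[w\dd x+\tfrac12\sigma w^2\dd\tau,\qquad \sigma\dd x-\tfrac12(1-\sigma^2)w\dd\tau\]
are closed. For the inverse map, this is \eqref{e:two}.
\end{proof}

We now make this solution periodic. Extend its values at $\tau=0$ from $0<|x|\le3/2$ to $4$-periodic functions, smooth away from $4\Z$, with $w>0$ and $|\sigma|<1$. The equations determine a formal Taylor series in $\tau$, which Borel's lemma realises on $1\le x\le3$. Glue this to the exact solution with a cutoff in $1\le|x|\le3/2$, where the two have the same Taylor series. The result solves \eqref{e:two} up to a smooth error that vanishes to infinite order at $\tau=0$. Finally apply \eqref{e:scaling} with $\lambda^{n-1}=1/N$, and restrict to $0\le t\le T$.

From now on $(w,\sigma)$ denotes this $4N$-periodic pair. It equals the self-similar solution for $|x|\le N$. Since $\lambda^n\tau\le1/N$, it solves \eqref{e:two} and \eqref{e:EV} up to negligible errors. The functions $w$, $1/w$ and $\sigma$ are moderate, $\rho_i\ge1/C$, and
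\begin{equation}\label{e:log}
\|w(0)\|_{L^\infty}\le C,\qquad\int_0^T\big\||w_x|+w|\sigma_x|\big\|_{L^\infty}\dd t\le C\log N .
\end{equation}
At $t=T$ we have $w\ge N^{m/n}/C$ for $|x|\le N^{-m(n-1)/n}$. As $p>n-1$, we can fix $m$ so that
\begin{equation}\label{e:gain0}
\frac1{4N}\int\big(\rho_1|u_1|^p+\rho_2|u_2|^p\big)(x,T)\dd x\ge N^{2p+1}.
\end{equation}

\subsection{Intermediate layers}
To smooth the interface, we need streams of every intermediate velocity that move in the same pressure $-E$ without forming shocks.

\begin{lem}\label{l:inter}
There is a moderate function $z(x,t,\phi)$, $\phi\in[0,\pi]$, equal to $u_1$ at $\phi=0$ and to $u_2$ at $\phi=\pi$, such that $u_2\le z\le u_1$, the error $z_t+zz_x-E_x$ is negligible, and $\int_0^T\|z_x\|_{L^\infty}\dd t\le C\log N$.
\end{lem}

\begin{proof}
Regard $z\in[u_2,u_1]$ as an independent variable, and put
\[f=z-V,\qquad g=E-zf=(u_1-z)(z-u_2),\qquad\phi=\arg(f+\mathrm ig).\]
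Since $E=g+zf$, we have $(f^2+g^2)^{-1}\lesssim1$. Also $\phi_z=-(f^2+E)/(f^2+g^2)$. So $z\mapsto\phi$ has a moderate inverse, with the stated endpoint values. By \eqref{e:EV}, up to negligible errors, the operator $\partial_t+z\partial_x+E_x\partial_z$ sends $f$ to $-V_xf$ and $g$ to $-V_xg$. It therefore annihilates $\phi$, which gives the equation for the inverse function. Implicit differentiation gives
\[z_x=\frac{fE_x+EV_x}{f^2+E},\qquad\text{so}\qquad|z_x|\le|\partial_x\sqrt E|+|V_x| .\]
Now use \eqref{e:log}.
\end{proof}

\subsection{Layer coordinates}
Label the layers by $b\in\R/2\Z$. Let $\rho>0$ and $u$ be functions of $(x,b,t)$, even in $b$, such that
\begin{equation}\label{e:mass}
\rho_t+(\rho u)_x=0,\qquad\int_0^1\rho\dd b=1 .
\end{equation}
Put $Y=\int_0^b\rho$ and $D=\partial_t+u\partial_x$. Then $(x,b)\mapsto(x,hY)$ parametrises $\mathcal C$, with area element $h\rho\dd x\dd b$. Define
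\begin{equation}\label{e:U}
U(x,hY,t)=(u,hDY).
\end{equation}
In these coordinates $D_U=D$, and $U$ is divergence-free by \eqref{e:mass}. Given $P_0(x,t)$, let $P=P_0-h^2\int_0^b\rho D^2Y$. This is periodic in $b$, since the integrand is odd. The chain rule gives
\begin{equation}\label{e:residual}
D_UU+\nabla P=(Du+\partial_xP_0-h^2\mathcal N,\,0),\qquad
\mathcal N=\partial_x\int_0^b\rho D^2Y-Y_xD^2Y .
\end{equation}

Fix a smooth even function $\phi(b)\in[0,\pi]$, equal to $0$ for $|b|\le1/3$ and to $\pi$ for $2/3\le|b|\le1$. Fix smooth even $\chi_1,\chi_2\ge0$ supported in these two sets respectively, with $\int_0^1\chi_i=1$. Our leading terms are
\[u^0=z(x,t,\phi(b)),\qquad\rho^0=\chi_1\rho_1+\chi_2\rho_2,\qquad q^0=-E_x,\]
where $q$ stands for $\partial_xP_0$. At this order the intermediate layers have zero thickness.

\subsection{Correctors}
All functions in the next lemma are $4N$-periodic in $x$ and even in $b$.

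\begin{lem}\label{l:linear}
Let $f$, $g$ and $\rho^{\rm in}(x,b)$ be moderate, with $\int_0^1\rho^{\rm in}\dd b=0$. There are moderate $\dot\rho$, $\dot u$ and $\dot q=\dot q(x,t)$ with $\dot\rho|_{t=0}=\rho^{\rm in}$ and
\[\dot\rho_t+(\dot\rho u^0+\rho^0\dot u+g)_x=0,\qquad\dot u_t+(u^0\dot u)_x+\dot q=f,\qquad\int_0^1\dot\rho\dd b=0 .\]
\end{lem}

\begin{proof}
An equation $\varphi_t+(u^0\varphi)_x=\psi$ with moderate source and datum has a moderate solution. Indeed, $\partial_b^j\partial_x^k\varphi$ solves a transport equation with zeroth order coefficient $(k+1)u^0_x$, and $\int_0^T\|u^0_x\|_{L^\infty}\le C\log N$. One concludes by induction on $j$ and, for each $j$, on $k$.

Solve the first two equations in this way with $\dot q=0$ and $\dot u|_{t=0}=0$. Then $\int_0^1\dot\rho\dd b=M_x$, where $M$ is moderate and $M|_{t=0}=0$. It remains to cancel $M_x$ by a solution of the homogeneous equations.

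Let $D_i=\partial_t+u_i\partial_x$ and $F_i\varphi=\varphi_t+(u_i\varphi)_x$. Solve
\[F_1\big(\rho_1^{-1}D_1(M+\zeta)\big)+F_2\big(\rho_2^{-1}D_2\zeta\big)=0,\qquad\zeta|_{t=0}=\zeta|_{t=T}=0 .\]
This is a divergence form equation in $(x,t)$. It is elliptic, because $u_1-u_2=w$ gives
\[|\zeta_t|^2+|\zeta_x|^2\lesssim\rho_1^{-1}|D_1\zeta|^2+\rho_2^{-1}|D_2\zeta|^2 .\]
The Lax--Milgram solution is moderate: the energy estimate controls successive derivatives in $x$, and the equation then controls those in $t$, at a cost of a power of $N$ each time.

Put $\zeta_1=M+\zeta$, $\zeta_2=-\zeta$, $\omega_i=\rho_i^{-1}D_i\zeta_i$ and $\dot q=-F_1\omega_1=-F_2\omega_2$. Let $\omega$ solve
\[\omega_t+(u^0\omega)_x+\dot q=0,\qquad\omega|_{t=0}=\big[\cos^2(\phi/2)\,\omega_1+\sin^2(\phi/2)\,\omega_2\big]_{t=0}.\]
Then $\omega=\omega_i$ on the support of $\chi_i$. The function $\varrho=-\sum_i\chi_i\partial_x\zeta_i$ vanishes at $t=0$, and satisfies $\varrho_t+(\varrho u^0+\rho^0\omega)_x=0$ and $\int_0^1\varrho\dd b=-M_x$. Add $(\varrho,\omega)$ to $(\dot\rho,\dot u)$.
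\end{proof}

\begin{proof}[Proof of \eqref{e:gain} and \eqref{e:approx}]
Substitute $\sum_k\delta^k(\rho^k,u^k,q^k)$ into \eqref{e:mass} and into $Du+q=\delta^8\mathcal N$, with the initial condition
\[\rho|_{t=0}=(1-\delta)\rho^0|_{t=0}+\delta .\]
The equations of order zero hold up to negligible errors. Those of order $k\ge1$ have the form in Lemma \ref{l:linear}, with moderate sources made from earlier terms. Let $(\tilde\rho,\tilde u,q)$ be the sums up to order $J$.

To obtain \eqref{e:mass} exactly, put
\[j=\sum_{k+l\le J}\delta^{k+l}\rho^ku^l,\qquad\rho=\tilde\rho|_{t=0}-\int_0^tj_x,\qquad u=j/\rho .\]
The integral $\int_0^1j\dd b$ is independent of $x$ at each order, so $\int_0^1\rho\dd b=1$. The difference $\rho-\tilde\rho$ is negligible, and $j-\rho\tilde u=O(\delta^{J+1})$ with all derivatives. Thus $\rho_t+(\rho\tilde u)_x=O(\delta^{J+1})$ and $\rho|_{t=0}\ge\delta$. Integrating along the characteristics of $\tilde u$ gives the first of the bounds
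\begin{equation}\label{e:bounds}
\rho\ge N^{-C}\delta,\qquad\|u-\tilde u\|_{C^k}\lesssim\delta^{J-k},\qquad\int_0^T\|u_x\|_{L^\infty}\dd t\le C\log N,
\end{equation}
and the other two follow. The mean of $q$ in $x$ is $O(\delta)$. We remove it by passing to a frame that starts at rest and has the corresponding acceleration. This changes neither \eqref{e:mass} nor $\mathcal N$. Now $q=\partial_xP_0$ with $P_0$ periodic, and we define $U$ and $P$ as above.

Take $J\ge30$. Then $\|u\|_{C^{11}}+\|\rho\|_{C^{11}}\lesssim1$, and the error in \eqref{e:residual} is $O(\delta^{J-6})$ in $C^4$ as a function of $(x,b,t)$. In particular
\begin{equation}\label{e:Dub}
(Du)_b=O(h^2).
\end{equation}
In layer coordinates the flow of $U$ fixes $b$, and by \eqref{e:bounds} its derivatives up to order $10$ are $O(1)$. Changing to Cartesian coordinates costs a fixed power of $N^C/(h\delta)$. Hence there is an absolute integer $C_*\ge4$ such that, for large $A$, the two norms in \eqref{e:approx} are at most $\delta^{-C_*}$ and $\delta^{J-C_*}$. We take $\Lambda=\delta^{-C_*}$ and $J\ge C_*(J_0+1)$.

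Finally $U=(u^0,0)+O(\delta)$ and $\rho=\rho^0+O(\delta)$. So \eqref{e:gain} follows from \eqref{e:log} and \eqref{e:gain0}.
\end{proof}

\section{Estimate of the second variation}\label{s:coercive}
Here we prove \eqref{e:coercive}. Integrals and the $L^2$ norm $\|\cdot\|$ are taken with respect to $\mathrm dx\dd b\dd t$, and $\|f\|_D=\|f\|+\|Df\|$. Given $\xi=(\xi_1,\xi_2)$, put
\[\zeta=\xi_2-hY_x\xi_1,\qquad\gamma=\rho\xi_1,\qquad S=\|\xi_1\|_D+\|\zeta\|_D .\]
In layer coordinates $\xi\cdot\nabla=\xi_1\partial_x+(h\rho)^{-1}\zeta\partial_b$, so the condition $\Div\xi=0$ reads
\begin{equation}\label{e:constraint}
\zeta_b=-h\gamma_x .
\end{equation}

\subsection{Splitting the form}
Let $f$ vanish at $t=0$ and $t=T$. By \eqref{e:mass}, for any smooth $k$,
\begin{equation}\label{e:square}
\int\rho|Df+kf|^2=\int\rho\big(|Df|^2+(k^2-Dk)f^2\big).
\end{equation}
By the last bound in \eqref{e:bounds}, integration along characteristics gives
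\begin{equation}\label{e:poincare}
\|f\|_D\lesssim\|Df+kf\|\qquad\text{for }k\in\{0,u_x,-u_x\}.
\end{equation}
We have $D_UU=(Du,hD^2Y)$ and $(Du)_x=Du_x+u_x^2$. Using \eqref{e:Dub}, and \eqref{e:square} with $k=-u_x$, we find
\begin{equation}\label{e:split}
h^{-1}Q(\xi)=\int\rho|D\xi_1-u_x\xi_1|^2+Q_2(\zeta)+O(hS^2),\qquad
Q_2(f)=\int\rho|Df|^2+(D^2Y)_bf^2 .
\end{equation}
Next, $(DY)_b=-\rho u_x+u_bY_x$ and $(D^2Y)_b=D((DY)_b)+u_b(DY)_x$. Therefore
\[(D^2Y)_b=\rho(u_x^2-Du_x)+gu_b+Y_x(Du)_b,\qquad g=2D(Y_x).\]
With $Ff=f_t+(uf)_x$, \eqref{e:square} gives a second expression for $Q_2$:
\begin{equation}\label{e:Q2}
Q_2(f)=\int\rho|Ff|^2+\int gu_bf^2+O(h^2\|f\|^2).
\end{equation}
The unsigned term in \eqref{e:split} is small for long waves, and the one in \eqref{e:Q2} is small for short waves. We now separate the two.

\subsection{Separating long and short waves}
Fix a smooth even $l:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $L_K=l(-\mathrm i\partial_x/K)$. We use the standard commutator bounds
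\[\|[L_K,a]f\|\le CK^{-1}\|a_x\|_{L^\infty}\|f\|,\qquad\|L_Kf\|_D\lesssim\|f\|_D .\]
Take $K=\delta^{-2}$, so that $hK^2=1$. Write $L=L_K$, $f^\flat=Lf$ and $f^\sharp=f-Lf$.

The commutator $[F,L]$ is not small as an operator. It is small on $\zeta$, because long waves are shared by layers that move at different speeds.

\begin{lem}\label{l:separate}
$\displaystyle\int\rho|F\zeta|^2\ge\int\rho|F\zeta^\flat|^2+\int\rho|F\zeta^\sharp|^2-O(K^{-1}S^2)$.
\end{lem}

\begin{proof}
Let $f=L_{4K}\zeta$. We first show that $\|f_x\|\lesssim S$. By \eqref{e:constraint}, $f_b=-h\partial_xL_{4K}\gamma$. Writing $\partial_t=D-u\partial_x$, we get $\|f_{bx}\|+\|f_{bt}\|\lesssim hK^2S=S$. So the average $\bar f$ of $f$ over $b$ satisfies $\|\nabla_{x,t}(f-\bar f)\|\lesssim S$, and hence $\|\bar f_t+u\bar f_x\|\lesssim S$. Subtract the values of $\bar f_t+u\bar f_x$ at the labels $b$ and $1-b$, for $0\le b\le1/3$. The velocities there differ by at least $N^{-C}$. This gives $\|\bar f_x\|\lesssim S$, and the claim follows.

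Now $[F,L]f=[u_x,L]f+[u,L]f_x$ has norm $O(K^{-1}S)$. The remainder $\zeta-f$ has frequencies at least $4K$, so
\[[F,L](\zeta-f)=-\partial_xL\big(u^\sharp(\zeta-f)\big),\qquad\|u^\sharp\|_{L^\infty}\lesssim K^{-2}.\]
Thus $\|[F,L]\zeta\|\lesssim K^{-1}S$. Since $\rho>0$, we have $\rho_x^2\le2\rho\|\rho_{xx}\|_{L^\infty}$, so $\partial_x\sqrt\rho=O(1)$. With $H=\sqrt\rho\,F\zeta$, it follows that
\[\int\rho\,F\zeta^\flat\,F\zeta^\sharp=\int(LH)\,(1-L)H+O(K^{-1}S^2).\]
The last integral is non-negative, because $l(1-l)\ge0$.
\end{proof}

\begin{lem}\label{l:small}
Both $\int(D^2Y)_b(\zeta^\flat)^2$ and $\int gu_b\big(\zeta^2-(\zeta^\flat)^2\big)$ are $O(K^{-1}S^2)$.
\end{lem}

\begin{proof}
By \eqref{e:constraint}, the first integral equals $2h\int D^2Y\,\zeta^\flat\,\partial_x\gamma^\flat=O(hKS^2)$.

For the second, let $\psi$ be the antiderivative of $\zeta^\sharp$ in $x$ with mean zero, and let $\chi=D\psi$. Then $\psi_b=-h\gamma^\sharp$, so
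\[\chi_x=F\zeta^\sharp,\qquad u_b\zeta^\sharp=\chi_b+hD\gamma^\sharp .\]
Also $L_{K/4}\chi=[L_{K/4},u]\zeta^\sharp$. Together with $\|\chi_x\|\lesssim S$, this gives $\|\chi\|\lesssim K^{-1}S$. Write $\zeta^2-(\zeta^\flat)^2=\zeta^\sharp f$ with $f=\zeta+\zeta^\flat$. Integrate by parts in $b$, use \eqref{e:constraint}, and integrate by parts in $x$:
\[\int gu_b\zeta^\sharp f=-\int g_bf\chi-h\int(\gamma+\gamma^\flat)(g\chi)_x+h\int gfD\gamma^\sharp=O(K^{-1}S^2).\qedhere\]
\end{proof}

Apply \eqref{e:Q2} to $\zeta$ and to $\zeta^\flat$. The two lemmas give
\[Q_2(\zeta)\ge Q_2(\zeta^\flat)+\int\rho|F\zeta^\sharp|^2-O(\delta^2S^2)\ge\int\rho\big(|D\zeta^\flat|^2+|F\zeta^\sharp|^2\big)-O(\delta^2S^2).\]
By \eqref{e:split}, \eqref{e:poincare} and the lower bound on $\rho$,
\[h^{-1}Q(\xi)\ge(N^{-C}\delta-N^C\delta^2)S^2 .\]
On the other hand, $\int_0^T\!\int_{\mathcal C}|D_U\xi|^2\lesssim hS^2$. For large $A$ we obtain \eqref{e:coercive}, with the constant $\delta^2\ge\Lambda^{-1}$. This completes the proof of Proposition \ref{p:cell}. \qed

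\section{Insertion into a background flow}\label{s:insert}
We prove Proposition \ref{p:insert}. In this section the exponents $C$ in $\Lambda^C$ depend only on $d$, and not on $J_0$. Constants that depend on $v^0$ are absorbed by taking $N$ large.

\subsection{Lagrangian formulation}
We work on $(\R/\mu^{-1}\Z)^d\times[0,T]$. Both periods of $\mathcal C$ divide $\mu^{-1}$. We may therefore regard $\Xi$ as a field on this torus that has two non-zero components and depends on two coordinates. For a map $X$ with $X-a$ periodic, put
\[\mathcal F(X)=\Big(\PP(\nabla X^\TT X_{tt}),\ \nabla\Delta^{-1}(\det\nabla X-1)\Big).\]
The Euler equations read $\mathcal F(X)=0$.

The solution with datum $v^0$ is analytic for a short time \cite{BB}, and so is its flow $\Phi$. Rescale its displacement by setting $\Upsilon(a,t)=\mu^{-1}\Phi(\mu a,\theta t)-a$. Then $\mathcal F(a+\Upsilon)=0$. We look for
\[X=X_0+\xi,\qquad X_0=a+\Xi+\Upsilon .\]

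The frequencies of the cell form a subgroup $\Gamma_0$ of rank two in $2\pi\mu\Z^d$. For a coset $\Gamma$ of $\Gamma_0$, let $|\Gamma|=\min_{\omega\in\Gamma}|\omega|$. Define
\[\|f\|_{k,s}=\sum_\Gamma\exp\Big(\frac{r|\Gamma|}\mu\Big)\Big(\sum_{\omega\in\Gamma}\langle\omega\rangle^{2s}\|\hat f(\omega)\|^2_{H^k(0,T)}\Big)^{1/2},\]
where $f=\sum\hat f(\omega)\mathrm e^{\mathrm i\omega\cdot a}$. We fix $r=r(v^0)>0$ smaller than the radius of analyticity of $\Phi$. Then
\begin{equation}\label{e:background}
\|\nabla\Upsilon\|_{2,3}+\|\Upsilon_{tt}\|_{0,4}\le C(v^0)(\theta+\theta^2/\mu)\le\Lambda^C\mu .
\end{equation}
We measure $\xi$ in $\|\cdot\|_{2,4}$. The values of $\mathcal F$ are pairs $(f,g)$ with $f$ divergence-free and $g$ a gradient, and we give them the norm $\|f\|_{0,4}+\|g\|_{2,4}$.

On each coset $\sum\langle\omega\rangle^{-4}\le\Lambda^C$. Hence $\Lambda^C\|f\|_{k,4}$ controls the $H^k_tC^2_a$ norm, even without the exponential weight. The weight is submultiplicative, so Young's inequality also gives
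\[\|fg\|_{k,s}\le\Lambda^C\|f\|_{2,s}\|g\|_{k,s}\qquad(k=0,2;\ s=3,4).\]
The map $\mathcal F$ loses no derivatives, as in \cite{EM}. Indeed, the curl of $\nabla f^\TT g$ contains only first derivatives, and $\|\PP H\|_{0,4}\le C\|H\|_{0,3}+C\|\curl H\|_{0,3}$. So
\begin{equation}\label{e:B1}
\|\PP(\nabla f^\TT g)\|_{0,4}\le\Lambda^C\|\nabla f\|_{2,3}\|g\|_{0,4}.
\end{equation}
Let $\mathcal D$ be the symmetric $d$-linear form associated with the determinant, and let $H_2,\dots,H_d$ be Jacobian matrices. By Piola's identity, $\mathcal D(\nabla f,H_2,\dots,H_d)$ is the divergence of a multilinear expression in $f,H_2,\dots,H_d$. Using this for $|\omega|\le1$, and the product estimate directly for $|\omega|>1$, we get
\begin{equation}\label{e:B2}
\|\nabla\Delta^{-1}\mathcal D(\nabla f,H_2,\dots,H_d)\|_{2,4}\le\Lambda^C\|f\|_{2,4}\prod_j\|H_j\|_{2,3}.
\end{equation}
Every term of $\mathcal F(X_0)-\mathcal F(Z)-\mathcal F(a+\Upsilon)$ contains both $\Xi$ and one of $\nabla\Upsilon$, $\Upsilon_{tt}$. So \eqref{e:approx} and \eqref{e:background}--\eqref{e:B2} give, for $\|\xi\|_{2,4}\le1$,
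\begin{equation}\label{e:newton}
\|\mathcal F(X_0)\|\le\Lambda^{C-J_0},\qquad\|\mathcal F'(X_0+\xi)-\mathcal F'(Z)\|\le\Lambda^C(\mu+\|\xi\|_{2,4}).
\end{equation}

\subsection{The two-point problem}
Let $\Pi$ be the projection onto the cosets with $|\Gamma|\le\kappa_0$.

\begin{lem}\label{l:inverse}
There is $\kappa_0=\Lambda^{-C}$ such that, on the range of $\Pi$, the operator $\mathcal F'(Z)$ has a linear right inverse $\mathcal R$ of norm at most $\Lambda^C$.
\end{lem}

\begin{proof}
Let $G=\nabla Z$, so that $\det G=1$. Then
\[\mathcal F'(Z)\xi=\big(\PP(G^\TT\xi_{tt}-G_{tt}^\TT\xi),\ (1-\PP)(G^{-1}\xi)\big).\]
This operator preserves each coset, so we may work on one coset $\kappa+\Gamma_0$ with $|\kappa|\le\kappa_0$. Given $(f,g)$, take $\xi=G(g+\eta)$, where $\eta$ is divergence-free and vanishes at $t=0,T$. We must solve
\begin{equation}\label{e:bvp}
\PP\mathcal A\eta=f-\PP\mathcal Ag,\qquad\mathcal A\eta=G^\TT(G\eta)_{tt}-G_{tt}^\TT G\eta .
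\end{equation}

Suppose first that $\kappa=0$ and that $\eta$ is real. Then
\[-\iint\eta\cdot\mathcal A\eta=\iint|(G\eta)_t|^2+G\eta\cdot G_{tt}\eta,\qquad G_{tt}=\big(\nabla(D_UU)\circ Z\big)G .\]
The first two components of $(G\eta)\circ Z^{-1}$ form a divergence-free field on $\mathcal C$, and they contribute the value of $Q$ on that field. Each further component contributes $\iint|\partial_t\eta_j|^2$. By \eqref{e:coercive} and Poincar\'e's inequality in time,
\begin{equation}\label{e:LM}
-\operatorname{Re}\iint\bar\eta\cdot\mathcal A\eta\ge\Lambda^{-C}\|\eta\|_{H^1_tL^2_a}^2 .
\end{equation}
This extends to complex $\eta$ by taking real and imaginary parts.

For general $\kappa$, write $\eta=\mathrm e^{\mathrm i\kappa\cdot a}\eta_0$. As $\mathcal A$ contains no derivatives in $a$, the form takes the same value on $\eta$ and $\eta_0$. It is bounded by $\Lambda^C$ on $H^1_tL^2_a$. We have $(\omega+\kappa)\cdot\hat\eta_0(\omega)=0$, and $|\omega|\ge\Lambda^{-1}$ for $\omega\in\Gamma_0\setminus\{0\}$. Hence $\|(1-\PP)\eta_0\|\le\Lambda\kappa_0\|\eta_0\|$ in $H^1_tL^2_a$. So \eqref{e:LM} persists if $\kappa_0$ is a small enough power of $\Lambda^{-1}$.

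The Lax--Milgram lemma now solves \eqref{e:bvp}. Translations commute with $\PP$, so difference quotients bound $\eta$ in $H^1_tH^4_a$. The equation then bounds $\PP(G^\TT G\eta_{tt})$ in $L^2_tH^4_a$. Since $G^\TT G\ge\Lambda^{-C}$, the same argument at each fixed time bounds $\eta_{tt}$ in $L^2_tH^4_a$. Each step costs a factor $\Lambda^C$.
\end{proof}

Take $J_0$ large. By \eqref{e:newton}, the map $y\mapsto y-\Pi\mathcal F(X_0+\mathcal Ry)$ is a contraction on a ball of radius $2\Lambda^{C-J_0}$ in the range of $\Pi$. Its fixed point gives $\xi=\mathcal Ry$ and $X=X_0+\xi$ with
\[\Pi\mathcal F(X)=0,\qquad\|\mathcal F(X)\|\le1,\qquad\|\xi\|_{H^2_tC^2_a}+\|\xi\|_{C^1_tC^2_a}\le1 .\]
Only cosets with $|\Gamma|>\kappa_0$ occur in $\mathcal F(X)$, and we may assume $\kappa_0\ge\mu^{1/4}$. Removing the weight, we see that the two components of $\mathcal F(X)$ are at most
\[\Lambda^C\varepsilon,\qquad\varepsilon=\exp(-r\mu^{-3/4}),\]
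in $L^2_tC^2_a$ and $H^2_tC^2_a$ respectively.

\subsection{Return to Eulerian variables}
On $\T^d\times[0,\theta T]$, let $\tilde X(x,t)=\mu X(x/\mu,t/\theta)$. This map is homotopic to the identity and its Jacobian is close to $1$, so it is a diffeomorphism at each time. Put
\[\tilde W=\tilde X_t\circ\tilde X^{-1},\qquad W=\PP\tilde W .\]
Then $\|\tilde W\|_{L^\infty}+\theta\|\nabla\tilde W\|_{L^\infty}\le\Lambda^C$. The divergence of $\tilde W$ is $(\partial_t\log\det\nabla\tilde X)\circ\tilde X^{-1}$, which is at most $\mu^{-C}\varepsilon$ in $C_tC^1_x$. By Schauder estimates, so is the gradient field $\tilde W-W$. The field $\tilde W_t+\tilde W\cdot\nabla\tilde W=\tilde X_{tt}\circ\tilde X^{-1}$ is a gradient, up to an error $\mu^{-C}\varepsilon$ in $L^2_{x,t}$. Since $\partial_t(\tilde W-W)$ is also a gradient, \eqref{e:W1} follows when $J_0$ and $N$ are large.

Finally,
\[\tilde W(\tilde X(x,t),t)=\Phi_t(x,t)+N^{-1}(U\circ Z+\xi_t)(x/\mu,t/\theta).\]
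At $t=0$ we have $|\tilde X-x|\le\mu$ and $\Phi_t=v^0$, so \eqref{e:gain} gives the first bound in \eqref{e:W2}. At $t=\theta T$, the map $\tilde X$ tends uniformly to the identity as $N\to\infty$. So $\tilde X^{-1}(B)$ contains whole cells of total volume at least $|B|/2$. As $Z$ preserves area, \eqref{e:gain} gives the second bound. \qed

\appendix
\section{The relative energy inequality}
\begin{lem}[cf.\ \cite{Li,BDS}]\label{l:relative}
Let $W\in C([0,T];C^1(\T^d))$ be divergence-free with $W_t\in L^2_{x,t}$, and put $f=\PP(W_t+W\cdot\nabla W)$. Let $v$ be an admissible weak solution $(\nu=0)$ or a Leray--Hopf solution $(\nu>0)$. Then for all $t\le T$,
\[\|v(t)-W(t)\|_{L^2}\le\Big(\|v(0)-W(0)\|_{L^2}+\|f\|_{L^1_tL^2_x}+\sqrt\nu\,\|\nabla W\|_{L^2_{x,t}}\Big)\exp\int_0^t\|\nabla W\|_{L^\infty}.\]
\end{lem}

\begin{proof}
By approximation, $W$ can be used as a test function. Combine the resulting identity with the energy inequality for $v$ and the energy identity for $W$. For $y=v-W$ this gives
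\[\tfrac12\|y(t)\|_{L^2}^2\le\tfrac12\|y(0)\|_{L^2}^2-\int_0^t\!\!\int y\cdot(y\cdot\nabla W+f)+\nu\int_0^t\!\!\int\big(\nabla v:\nabla W-|\nabla v|^2\big).\]
The last integrand is at most $|\nabla W|^2/4$. Apply Gr\"onwall's inequality.
\end{proof}

\begin{thebibliography}{BDSV}\small
\bibitem[Ar]{Ar} V. Arnold, Sur la g\'eom\'etrie diff\'erentielle des groupes de Lie de dimension infinie et ses applications \`a l'hydrodynamique des fluides parfaits, Ann. Inst. Fourier 16 (1966).
\bibitem[BB]{BB} C. Bardos, S. Benachour, Domaine d'analycit\'e des solutions de l'\'equation d'Euler dans un ouvert de $\R^n$, Ann. Scuola Norm. Sup. Pisa 4 (1977).
\bibitem[BT]{BT} C. Bardos, E. Titi, Loss of smoothness and energy conserving rough weak solutions for the 3d Euler equations, Discrete Contin. Dyn. Syst. Ser. S 3 (2010).
\bibitem[Br89]{Br89} Y. Brenier, The least action principle and the related concept of generalized flows for incompressible perfect fluids, J. Amer. Math. Soc. 2 (1989).
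\bibitem[Br97]{Br97} Y. Brenier, A homogenized model for vortex sheets, Arch. Ration. Mech. Anal. 138 (1997).
\bibitem[Br03]{Br03} Y. Brenier, Remarks on the derivation of the hydrostatic Euler equations, Bull. Sci. Math. 127 (2003).
\bibitem[BDS]{BDS} Y. Brenier, C. De Lellis, L. Sz\'ekelyhidi, Weak-strong uniqueness for measure-valued solutions, Comm. Math. Phys. 305 (2011).
\bibitem[BDSV]{BDSV} T. Buckmaster, C. De Lellis, L. Sz\'ekelyhidi, V. Vicol, Onsager's conjecture for admissible weak solutions, Comm. Pure Appl. Math. 72 (2019).
\bibitem[CX]{CX} Q. Chen, Y. Xie, Vortex ring expansion mechanism for strong ill-posedness of the Navier--Stokes equations, arXiv:2612.03927.
\bibitem[CMO]{CMO} D. C\'ordoba, L. Mart\'inez-Zoroa, W. O\.za\'nski, Instantaneous gap loss of Sobolev regularity for the 2D incompressible Euler equations, arXiv:2210.17458.
\bibitem[DRS]{DRS} S. Daneri, E. Runa, L. Sz\'ekelyhidi, Non-uniqueness for the Euler equations up to Onsager's critical exponent, Ann. PDE 7 (2021).
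\bibitem[DW]{DW} J. Demmel, E. Wiedemann, Global existence of admissible weak solutions for the incompressible Euler equations, arXiv:2612.15427.
\bibitem[DR]{DR} J. Duchon, R. Robert, Global vortex sheet solutions of Euler equations in the plane, J. Differential Equations 73 (1988).
\bibitem[EM]{EM} D. Ebin, J. Marsden, Groups of diffeomorphisms and the motion of an incompressible fluid, Ann. of Math. 92 (1970).
\bibitem[Ga]{Ga} L. Galeati, The 2D Euler equations are well-posed for generic initial data in $L^2$, arXiv:2604.14100.
\bibitem[Gr]{Gr} E. Grenier, On the derivation of homogeneous hydrostatic equations, M2AN 33 (1999).
\bibitem[GXZ]{GXZ} M. Guo, S. Xiong, C. Zhao, Instantaneous loss of global H\"older regularity for the two-dimensional Euler equations, arXiv:2612.46522.
\bibitem[Is]{Is} P. Isett, A proof of Onsager's conjecture, Ann. of Math. 188 (2018).
\bibitem[JMO]{JMO} I.-J. Jeong, L. Mart\'inez-Zoroa, W. O\.za\'nski, Instantaneous continuous loss of Sobolev regularity for the 3D incompressible Euler equation, arXiv:2508.06333.
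\bibitem[KMY]{KMY} C. Khor, C. Miao, W. Ye, Infinitely many non-conservative solutions for the three-dimensional Euler equations with arbitrary initial data in $C^{1/3-\varepsilon}$, arXiv preprint, April 2022.
\bibitem[Li]{Li} P.-L. Lions, Mathematical Topics in Fluid Mechanics, Vol.~1, Oxford, 1996.
\bibitem[Lu]{Lu} X. Luo, Illposedness of incompressible fluids in supercritical Sobolev spaces, arXiv:2404.07813.
\bibitem[Ta]{Ta} V. Talanov, Self focusing of wave beams in nonlinear media, JETP Lett. 2 (1965).
\bibitem[Za]{Za} V. Zakharov, Benney equations and quasiclassical approximation in the method of the inverse problem, Funct. Anal. Appl. 14 (1980).
\bibitem[Zh]{Zh} F. Zheng, Finite-time blowup of the Euler equation without forcing, arXiv:2610.02509.
\end{thebibliography}
\end{document}
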